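\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}

\begin{document}

\title{A construction of negatively curved symplectic four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed symplectic $4$-manifold of signature zero carrying a Riemannian metric with negative curvature operator. It is symplectic for both orientations, and its fundamental group is not a K\"ahler group.
\end{abstract}

\maketitle

\section{Introduction}

A well-known question asks whether a closed real hyperbolic $4$-manifold can be symplectic. LeBrun \cite{L} conjectured that the Seiberg--Witten invariants of such manifolds vanish, which by Taubes' theorem \cite{Ta} points to a negative answer (see also the discussion in \cite{R}). Agol--Lin \cite{AL} proved the vanishing for some examples.

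In variable negative curvature there are the complex hyperbolic manifolds and their relatives due to Mostow--Siu \cite{MS} and Stover--Toledo \cite{ST}. All of these are K\"ahler. To our knowledge it has been open whether a closed negatively curved symplectic manifold has to be homotopy equivalent to a K\"ahler one, and whether in dimension four it can have signature zero, as real hyperbolic manifolds do. The closest result is the construction by Kent--Leininger \cite{KL} of atoroidal surface bundles over surfaces. These are symplectic by \cite{Th}, but even the Gromov hyperbolicity of their fundamental groups is recorded as open in \cite{DDLRS}.

In this paper we answer both questions.

\begin{mainthm}
There is a closed connected orientable smooth $4$-manifold $W$ such that:
\begin{enumerate}
\item $W$ has a Riemannian metric with negative curvature operator, in particular with negative sectional curvature;
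\item each orientation of $W$ is induced by a symplectic form;
\item the signature of $W$ is zero, and $\pi_1(W)$ is not the fundamental group of a compact K\"ahler manifold.
\end{enumerate}
\end{mainthm}

Thus LeBrun's conjecture does not extend from constant curvature to negative curvature operator and zero signature; cf.\ Corollary \ref{sw}. We do not settle the conjecture itself.

\medskip
{\bf The basic construction.}
\medskip

\noindent
{\bf Step 1.} Take a finite directed graph $\Gamma$ of large girth, with two incoming and two outgoing edges at every vertex.

\medskip\noindent
{\bf Step 2.} Take a closed hyperbolic $3$-manifold $M$ tiled by right-angled dodecahedra, and for every vertex $v$ of $\Gamma$ a separating totally geodesic surface $H_v\subset M$ made of faces of the tiling.

\medskip\noindent
{\bf Step 3.} Take a copy of $M\times[0,1]$ for every edge of $\Gamma$. At the vertex $v$, match the incoming copies with the outgoing ones in one way on one side of $H_v$, and in the other way on the other side.

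\medskip
The result $W$ is an irregular branched cover of $M\times S^1$. It is symplectic because all faces of the tiling are transverse to one volume preserving flow with a cross-section. It has an evident metric of non-positive curvature, with many flat directions. If that metric could not be deformed to negative curvature, then the flat directions would carry a measure annihilating all first variations of the curvature. The main idea is to cut down the support of such a measure in several rounds, until nothing is left.

The use of branched covers to create negative curvature goes back to Gromov \cite{Gr} and Gromov--Thurston \cite{GT}; see also Brady \cite{Br}. For covers of cubical tori of high dimension that branch on every sheet there are obstructions, due to Bestvina and R.~Kropholler \cite{Kr}. In our cover the branch locus changes from sheet to sheet. The flow is obtained from the combinatorial game of Jankiewicz--Norin--Wise \cite{JNW}, which builds on \cite{BB}. Our use of the Hahn--Banach theorem is in the spirit of Sullivan \cite{Su}.

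Section \ref{pre} contains preliminaries. In Section \ref{dod} we equip dodecahedral manifolds with flat collars and with the flow. In Section \ref{basic} we carry out Steps 1--3 and prove (2). Part (1) is proved in Section \ref{neg}, and part (3) in Section \ref{new}. Section \ref{final} contains some remarks.

\section{Preliminaries}\label{pre}

\subsection{Null bivectors}
For a Riemannian metric $g$, let $R_g$ be the curvature operator, viewed as a quadratic form on bivectors. Thus $R_g(u\wedge v)$ is the sectional curvature when $u,v$ are orthonormal. If $R_g\le 0$, we call $\xi$ \emph{null} when $R_g(\xi)=0$.

Write $\xi=\frac12\xi^{ij}e_i\wedge e_j$. For covectors $\theta,\theta'$, let $\xi(\theta)$ be the vector with components $\xi^{ij}\theta_j$, and let $\xi(\theta',\theta)=\theta'(\xi(\theta))$. For a smooth symmetric $2$-tensor $h$ put
\[
L_\xi(h)=\xi^{ij}\xi^{kl}\,\nabla_i\nabla_k h_{jl}.
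\]
We use three cases of this formula. A function $u$ is \emph{affine} if $du$ is parallel.
\begin{enumerate}
\item[(a)] If $u$ is affine, then $L_\xi(f\,du^2)=\Hess f(\xi(du),\xi(du))$.
\item[(b)] $L_\xi(fg)=\sum_j\Hess f(\xi(\theta_j),\xi(\theta_j))$, for an orthonormal coframe $(\theta_j)$.
\item[(c)] On a product $X\times B$, let $\xi$ project to zero in $\Lambda^2TB$, and let $k$ be a tensor pulled back from $B$. Then $L_\xi(k)=0$. More generally, $L_\xi(F(u)k)=F''(u)\,k(\xi(du),\xi(du))$ for an affine function $u$ on $X$.
\end{enumerate}

\begin{lem}\label{hb}
Let $(W,g)$ be closed, with $R_g\le0$. Suppose that $W$ has no metric with negative curvature operator. Then there is a probability measure $\mu$ on the set of unit null bivectors such that $\int L_\xi(h)\,d\mu(\xi)=0$ for all $h$.
\end{lem}
\begin{proof}
By the variation formula for the curvature tensor \cite[Theorem 1.174]{Be}, the derivative of $R_{g+\varepsilon h}(\xi)$ at $\varepsilon=0$ is $-\frac12L_\xi(h)$ plus terms containing the factor $\xi^{ij}R_{ijkl}$. That factor vanishes for null $\xi$, because $R_g$ is semidefinite. So if $L_\xi(h)>0$ for all unit null $\xi$, then by compactness $R_{g+\varepsilon h}<0$ for small $\varepsilon>0$.

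Hence the linear space of functions $\xi\mapsto L_\xi(h)$ misses the open cone of positive continuous functions on the compact set of unit null bivectors. Apply the theorems of Hahn--Banach and Riesz.
\end{proof}

Given such a $\mu$, we call the bivectors in its support \emph{active}. We have:
\begin{equation}\tag{$*$}
\text{if $L_\xi(h)\ge0$ for all active $\xi$, then $L_\xi(h)=0$ for all active $\xi$.}
\end{equation}
A function $\chi$ is \emph{flat along} a vector $w$ if $d\chi(w)=0$ and $\Hess\chi(w,w)=0$. This holds if $\chi$ is locally constant, or is pulled back from a local Riemannian factor orthogonal to $w$. It is preserved by products of functions.

\begin{lem}[Cut-off]\label{cut}
Let $\chi\ge0$ be a smooth function supported in an open set $\Omega$, all of whose loops are contractible in $W$.
\begin{enumerate}
\item Let $u$ be affine on $\Omega$. If $\chi$ is flat along $\xi(du)$ for every active $\xi$ over $\Omega$, then $\xi(du)=0$ for every active $\xi$ over $\{\chi>0\}$.
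\item If $\chi$ is flat along $\xi(\theta)$ for every active $\xi$ and every covector $\theta$, then there is no active bivector over $\{\chi>0\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Lift $\Omega$ to the universal cover, and let $\rho$ be the squared distance from a point there. Then $\Hess\rho\ge2g$. If $\chi$ is flat along $w$, then $\Hess(\chi\rho)(w,w)\ge2\chi|w|^2$. Apply $(*)$ to $\chi\rho\,du^2$ and to $\chi\rho\,g$, respectively.
\end{proof}

\subsection{The right-angled dodecahedron}
Let $D\subset\HH^3$ be the regular right-angled dodecahedron. Let $C$ be the group generated by the reflections $r_c$ in its faces $c$. The translates of $D$ are the \emph{chambers}. The planes spanned by their faces are the \emph{walls}, and the geodesics spanned by their edges are the \emph{lines}.

Every wall has a \emph{type}, which is a face of $D$. Two distinct walls can meet only if their types are adjacent. A line meets orthogonally, in alternation, walls of two non-adjacent types, namely the faces at the two ends of an edge of $D$. This unordered pair is the \emph{type} of the line. The set $T$ of types of lines has $30$ elements.

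A \emph{dodecahedral manifold} is the quotient $M$ of $\HH^3$ by a finite index subgroup of the kernel of the abelianization $C\to(\ZZ/2)^{12}$. It is a closed orientable manifold. The images of chambers, walls and lines are embedded in $M$, and we use the same names for them.

\section{Dodecahedral manifolds}\label{dod}

\subsection{Co-orienting the walls}
The following is a legal system in the sense of \cite{JNW}.

\begin{lem}\label{coor}
The walls of a dodecahedral manifold can be co-oriented so that every chamber has six outward and six inward faces, and each of these two families has connected union.
\end{lem}
\begin{proof}
The faces of $D$ correspond to the vertices $\epsilon e_i+\delta\varphi e_{i+1}$ of an icosahedron, where $i\in\ZZ/3$, $\epsilon,\delta=\pm1$, and $\varphi$ is the golden ratio. Denote them by $(i,\epsilon,\delta)$. The neighbours of $(i,\epsilon,\delta)$ are
\[
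(i,-\epsilon,\delta),\qquad (i+1,\delta,\pm1),\qquad (i-1,\pm1,\epsilon).
\]
A \emph{state} is a function $\sigma\colon\ZZ/3\times\{\pm1\}\to\{\pm1\}$ whose six values have product $1$. It declares the faces $(i,\epsilon,\sigma(i,\epsilon))$ outward and the others inward.

By the condition on the product, some $\sigma(i_0,\cdot)$ is constant. The outward face indexed by $(i,\epsilon)$ is adjacent to the one indexed by $(i+1,\sigma(i,\epsilon))$. Iterating, we get from any outward face to the one indexed by $(i_0+1,\sigma(i_0,\cdot))$. So the outward faces have connected union. The inward faces are the outward faces of the state $-\sigma$, so the same holds for them.

The \emph{move} of the face $c=(i,\epsilon,\delta)$ changes the sign of $\sigma$ at $(i,\epsilon)$ and at $(i+1,-\delta)$. It changes the status of $c$, and of no neighbour of $c$. The moves are commuting involutions of the set of states, so they define an action of $(\ZZ/2)^{12}$, and hence of $C$. Fix a state $\sigma_0$, and give the chamber $wD$ the state $w\sigma_0$. Then the two chambers containing a face co-orient it in the same way, and adjacent faces in one wall are co-oriented consistently. The assignment descends to $M$.
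\end{proof}

We fix these co-orientations.

\subsection{Flat collars}\label{collars}
We now thicken every wall to a product. For a wall $H$, let $y_H$ be the hyperbolic sine of the signed distance from $H$, defined near $H$. Choose a smooth odd function $y$ with the following properties:
\begin{itemize}
\item $y=0$ on $[0,1]$, $y'>0$ on $(1,\infty)$, and $y$ is convex on $[0,\infty)$;
\item $y'=1$ on a neighbourhood of $[2,\infty)$, and $y(2)$ is very small.
\end{itemize}
Let $M'$ consist of the points $x\in M$ together with a choice, for each wall with $|y_H(x)|<y(2)$, of a number $s_H$ satisfying $y(s_H)=y_H(x)$. Let $\Phi\colon M'\to M$ be the projection. Let $\gamma$ be the pull-back of the hyperbolic metric by $\Phi$, and put
\[
g_M=\gamma+\sum_H\bigl(1-y'(s_H)^2\bigr)\,ds_H^2 .
\]

Near a point close to $k$ walls, use the hyperboloid model $x_0=(1+\sum y_i^2+|b|^2)^{1/2}$, where $y_1,\dots,y_k$ belong to these walls and $b\in\RR^{3-k}$. The coordinates $(s_1,\dots,s_k,b)$ form a smooth atlas of $M'$. In these coordinates $g_M$ is the metric induced from Minkowski space on the graph of
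\[
x_0(s,b)=\Bigl(1+\sum y(s_i)^2+|b|^2\Bigr)^{1/2}.
\]
Since $yy''\ge0$, the Hessian of this function is positive semidefinite. Its kernel is spanned by the $\partial/\partial s_i$ with $|s_i|\le1$. By the Gauss equation, $R_{g_M}$ is a negative multiple of the second exterior power of this Hessian.

The manifold $M'$ is homeomorphic to $M$, and it is tiled in the same way by the walls $\{s_H=0\}$. From now on we write $M$ for $(M',g_M)$. The \emph{collar} of $H$ is the set $\{|s_H|\le1\}$; it is isometric to $H\times[-1,1]$. We have shown the following.

\begin{lem}\label{prod}
We have $R_{g_M}\le0$. Let $x$ lie in exactly $k$ collars. Near $x$, their intersection is isometric to a part of a product $[-1,1]^k\times B$, with the corresponding $s_H$ as coordinates on the first factor. There $\gamma$ is pulled back from a Riemannian metric on $B$, and the remaining $s_H$ are functions on $B$. A bivector at $x$ is null if and only if it projects to zero in $\Lambda^2TB$.
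\end{lem}

Since this product has full dimension, derivatives at $x$ can be computed in it, even when $x$ lies on its boundary.

\subsection{A transverse flow}

\begin{prop}\label{flow}
There are a closed $1$-form $\alpha$ and a closed $2$-form $\beta$ on $M$ such that $\alpha\wedge\beta$ is a volume form and $\beta$ restricts to an area form on every wall.
\end{prop}
\begin{proof}
Let $\kappa\colon\RR\to[0,1]$ be smooth, with $\kappa=0$ on $(-\infty,-1]$, $\kappa(0)=\frac12$, $\kappa=1$ on $[1,\infty)$, and $\kappa'>0$ on $(-1,1)$. The closed form $\alpha_0=\sum_H\kappa'(s_H)\,ds_H$ vanishes exactly outside the open collars.

In a chamber $K$, put $f_+=\sum\kappa(s_H)$, summed over the outward faces, and $f_-=\sum(1-\kappa(s_H))$, summed over the inward faces. Then $\alpha_0=df_0$ on $K$, where $f_0=f_+-f_-$. The functions $f_\pm$ depend on disjoint sets of coordinates, and each has non-zero differential where it is positive.

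The set $E=\{f_++f_-\le\frac14\}$ is a smooth ball in the interior of $K$, obtained by shrinking $K$ and rounding its corners. The parts of $\partial E$ where $f_+>0$ and where $f_->0$ correspond to regular neighbourhoods of the outward and of the inward faces. They are connected by Lemma \ref{coor}. Moreover $f_0|_{\partial E}$ has no critical value in $(-\frac14,\frac14)$. So each of its levels in that range is a single circle.

Put $V_K=E\cap\{|f_0|\le\frac18\}$. A flow that decreases $f_+$ and fixes $f_-$ pushes the disc $\partial E\cap\{f_0\ge\frac18\}$ onto the top $E\cap\{f_0=\frac18\}$ of $V_K$. The bottom is treated in the same way. So $V_K$ is a ball, bounded by two level discs and by an annulus fibred by level circles. Diffeomorphisms of $S^2$ extend over the ball \cite{Sm}. Hence there is a diffeomorphism $V_K\cong D^2\times[-\frac18,\frac18]$ whose last coordinate $f$ equals $f_0$ near $\partial V_K$. Let $\alpha=df$ on each $V_K$, and $\alpha=\alpha_0$ elsewhere. This is a closed form without zeros.

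Call a vector $w$ \emph{positive} if $\alpha(w)>0$, and $ds_H(w)>0$ for each wall $H$ through its base point. This is an open convex condition. We claim that every point $x$ lies on a closed positive curve.

First, suppose that $x$ is not interior to any $V_K$. Increase to $1$ all the coordinates $s_H(x)$ that lie in $(-1,1)$. This path ends at a zero of $\alpha_0$, and it is positive until just after it first enters the interior of some $V_K$. In the same way $x$ is reached by a positive path from the interior of some $V_K$.

Next, let $K'$ be adjacent to $K$ along an outward face of $K$. The segment crossing the middle of that face contains a positive path from the top of $V_K$ to the bottom of $V_{K'}$. By the product structures, positive paths then lead from every interior point of $V_K$ to every interior point of $V_{K'}$. The directed graph of chambers is finite and connected, with all in-degrees and out-degrees equal to six. It is therefore strongly connected, and the claim follows.

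We may take the closed curve through $x$ smooth and embedded. Fix a volume form $\mathrm{vol}$. A thin tube around the curve carries a closed form $\iota_Y\mathrm{vol}$, pulled back from a bump form on the cross-section. Here $Y$ is everywhere positive or zero, and is positive at $x$. A finite sum of such forms is a closed form $\beta=\iota_Y\mathrm{vol}$ with $Y$ positive everywhere. It has the required properties.
\end{proof}

\section{The basic construction}\label{basic}

\noindent
{\bf Step 1.}
Put $P=12\cdot31$. Let $\Gamma_0$ be the directed graph on $\ZZ/P$ with two edges from $j$ to $j+1$, for every $j$. Label the twelve multiples of $31$ bijectively by the faces of $D$, and call them \emph{periodic}. Label the $30$ vertices between any two consecutive periodic ones bijectively by $T$, and call them \emph{private}. Put
\[
A=60\cdot4^{P+2}.
\]
Let $\Gamma$ be a finite connected cover of $\Gamma_0$ of girth greater than $3P(A+1)$, with the induced directions and labels. It exists because free groups are residually finite. Let $m$ be the number of its vertices.

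\medskip\noindent
{\bf Step 2.}
Index the $m$ reflections of the dihedral group of order $2m$ by the vertices of $\Gamma$. For $\tau=\{c,d\}\in T$, let $\pi_\tau$ be the homomorphism from $C$ to this group that sends $r_c,r_d$ to the two standard generators and kills the other $r_a$. Let $M$ be the dodecahedral manifold defined by the intersection of the kernels of the abelianization and of all the $\pi_\tau$.

If $v$ is periodic with label $c$, let $H_v\subset M$ be the union of the walls of type $c$. If $v$ is private with label $\tau$, let $H_v$ be the image of the union of those walls of $\HH^3$ whose reflection is sent by $\pi_\tau$ to the reflection indexed by $v$.

\begin{lem}\label{surf}
\begin{enumerate}
\item The walls in $H_v$ are pairwise disjoint, and $H_v$ is the common boundary of two complementary unions of chambers $M_v^+$ and $M_v^-$.
\item Every wall lies in $H_v$ for at most $30$ private vertices $v$.
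\item If $v$ is private with label $\tau$, then every line of type $\tau$ crosses $H_v$.
\end{enumerate}
\end{lem}
\begin{proof}
The walls in $H_v$ have equal or non-adjacent types, so they are disjoint. If $v$ is periodic with label $c$, give $wD$ a sign according to the parity of the number of letters $r_c$ in $w$. If $v$ is private, let the dihedral group act on the plane with fundamental sector $\Sigma$. Give $wD$ a sign according to the side of the mirror indexed by $v$ on which $\pi_\tau(w)\Sigma$ lies. In both cases the sign descends to $M$ and changes exactly across $H_v$. This gives (1).

A wall determines at most one $v$ for each $\tau$, which gives (2). The walls crossing a line of type $\{c,d\}$ have the reflections $w(r_cr_d)^jr_cw^{-1}$, for a fixed $w$ and all $j\in\ZZ$. These are mapped onto all $m$ reflections, which gives (3).
\end{proof}

\noindent
{\bf Step 3.}
For every edge of $\Gamma$ take a copy of $M\times[0,1]$, called its \emph{slab}, with second coordinate $t$. The \emph{middle} of a slab is the part where $\frac14<t<\frac34$. Let $e_1,e_2$ be the incoming and $e_1',e_2'$ the outgoing edges at $v$. Glue the top of the slab of $e_i$ to the bottom of the slab of $e_i'$ over $M_v^+$, and to the bottom of the slab of $e'_{3-i}$ over $M_v^-$. Let $W$ be the resulting space, and let $q\colon W\to M\times\RR/\ZZ$ be the natural map.

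At a vertex $v$, measure $t$ from the level of $v$. Each wall $H\subset H_v$ at that level has a neighbourhood $H\times S$. Here $S$ is the double cover of the rectangle $\{|s_H|\le1,\ |t|<\frac12\}$ branched at the origin. On $S$ we use the coordinate $\zeta$ with $\zeta^2=s_H+it$. Then $W$ is a closed connected smooth $4$-manifold. The map $q$ is smooth, and it is a local diffeomorphism outside the pairwise disjoint surfaces $H\times\{0\}$.

The next argument is the usual one for symplectic branched covers; cf.\ \cite{Go}.

\begin{prop}\label{symp}
The manifold $W$ has symplectic forms inducing both orientations.
\end{prop}
\begin{proof}
By Proposition \ref{flow}, the forms $\beta\pm\alpha\wedge dt$ are symplectic on $M\times\RR/\ZZ$, and they induce opposite orientations. Let $\omega_0$ be one of them, and orient $W$ by pulling back its orientation.

In each piece $H\times S$, orient $H$ by $\beta$, and orient $S$ so that the product orientation is that of $W$. Let $\eta\ge0$ be a $2$-form on $S$, positive at the origin. Choose its support so small that $\beta$ is positive on $H\times\{s_H(\zeta)\}$ for all $\zeta$ in it. Then $\omega=q^*\omega_0+\sum\eta$ is closed, and
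\[
\omega^2=q^*\omega_0^2+2\sum q^*\omega_0\wedge\eta .
\]
Both terms are non-negative. The first is positive off the surfaces $H\times\{0\}$, and the second is positive on them.
\end{proof}

Pull back $g_M+dt^2$ by $q$. On each factor $S$ this gives the cone metric $4|\zeta|^2|d\zeta|^2$. On the disc $\Delta=\{s_H^2+t^2<\frac1{16}\}\subset S$ replace it by $e^{2\phi}|d\zeta|^2$. Here $\phi$ is smooth and radial, has positive Laplacian on $\Delta$, and equals $\log(2|\zeta|)$ outside $\Delta$. (Take the potential of a radial bump of total mass $2\pi$.)

We obtain a smooth metric $g$ on $W$, which is locally a product $M\times\RR$ or $H\times S$. Hence $R_g\le0$. By Lemma \ref{prod}, every point lies in a product $X\times B$, where $X$ is a part of $[-1,1]^k\times\RR$ or of $[-1,1]^{k-1}\times S$. A null bivector projects to zero in $\Lambda^2TB$. Over $\Delta$ it also projects to zero in $\Lambda^2TS$.

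\section{Negative curvature}\label{neg}

In this section we prove part (1) of the Main Theorem. Suppose that it fails, and let $\mu$ be the measure given by Lemma \ref{hb} for $(W,g)$. We will show that there are no active bivectors, which is absurd.

Functions and tensors on $M$ are pulled back to $W$ without change of notation. The \emph{zone} of a wall $H$ is the set $\{\frac12<|s_H|<1\}\subset M$. Over the zone the function $s_H$ is affine. Most of the work goes into showing that $\xi(ds_H)=0$ for all active $\xi$ over the zone.

\subsection{Two local restrictions}

\begin{lem}\label{hor}
Let $\xi$ be active, at a point where $\frac12<|s_H|\le1$. Then $\xi(ds_H)$ has no component along $B$. If also $\frac12<|s_{H'}|\le1$ at that point, then $\xi(ds_H,ds_{H'})=0$.
\end{lem}
\begin{proof}
Let $F\ge0$ be smooth and even, supported in $(-2,2)$, zero on $[0,\frac12]$, and with $F,F''>0$ on $(\frac12,1]$. By (c), $L_\xi(F(s_H)\gamma)$ equals $F''(s_H)\,\gamma(\xi(ds_H),\xi(ds_H))$ over the collar of $H$, and is zero elsewhere. The first assertion follows from $(*)$.

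For $H'\ne H$ take $h=F(s_H)F(s_{H'})\,ds_{H'}^2$. For active $\xi$ we have
\[
L_\xi(h)=F''(s_H)F(s_{H'})\,\xi(ds_H,ds_{H'})^2
\]
over the collar of $H$, and $L_\xi(h)=0$ elsewhere. Where $|s_{H'}|>1$, this follows from (c). Where $|s_{H'}|\le1$, it follows from (a) and from the first assertion for $H'$. Apply $(*)$ again.
\end{proof}

\begin{lem}\label{hole}
Let $H\subset H_v$. Then $\xi(ds_H,dt)=0$ for every active $\xi$ that lies over the zone of $H$ and within $|t|<\frac18$ of the level of $v$.
\end{lem}
\begin{proof}
Let $G$ be smooth and even, supported in $[-1,1]$, with $G''>0$ on $[\frac18,1)$. Let $\chi\ge0$ be smooth, and positive exactly on $(-\frac18,\frac18)$. The tensor $h=G(s_H)\chi(t)\,dt^2$ on $H\times S$ is pulled back from $S$ and extends by zero. Over $\Delta$ we have $L_\xi(h)=0$, by (c). Outside $\Delta$ we have $L_\xi(h)=G''(s_H)\chi(t)\,\xi(ds_H,dt)^2$, by (a). This is non-negative, since $\Delta$ contains all points with $|s_H|,|t|\le\frac18$. Apply $(*)$.
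\end{proof}

\subsection{Cutting the fibres}
Let $x\in M$ lie in the zone of $H$. A wall $H'$ is \emph{near} $x$ if $|s_{H'}(x)|\le\frac12$. There are at most two such walls, and they cross $H$.

A \emph{box} at $x$ is a Riemannian product neighbourhood $U$ of $x$ with the following factors: a small interval of values of $s_H$ inside the zone; the interval $(-1,1)$ of values of $s_{H'}$, for each near wall $H'$; and a small ball in the remaining factor. We choose $U$ so that it misses the set $\{|s_{H''}|\le\frac12\}$ for every wall $H''$ that is not near $x$.

Fix a smooth even function $\vartheta\colon\RR\to[0,1]$, supported in $(-1,1)$ and equal to $1$ near $[-\frac12,\frac12]$. Let $\chi_U$ be the product of the functions $\vartheta(s_{H'})$, for the near walls, with bump functions on the other two factors that are positive at $x$. By Lemma \ref{hor},
\begin{equation}\label{box}
\text{$\chi_U$ is flat along $\xi(ds_H)$, for every active $\xi$ over $U$.}
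\end{equation}

Define a graph $\Gamma(x)$ as follows. Keep a vertex $v$ of $\Gamma$ if $H_v$ contains a wall near $x$. Split every other vertex into two bivalent vertices, according to the gluing of the slabs over $x$. The vertices with $H\subset H_v$ are split, by Lemma \ref{surf}(1). We call the resulting bivalent vertices \emph{holes}.

\begin{lem}\label{forest}
Let $\mathcal E$ be a set of edges such that $\xi(ds_H,dt)=0$ for all active $\xi$ over $U$ in the middles of their slabs. Suppose that cutting $\Gamma(x)$ at the holes and at the midpoints of the edges in $\mathcal E$ leaves a forest. Then $\xi(ds_H)=0$ for every active $\xi$ over $x$.
\end{lem}
\begin{proof}
The preimage of $U$ in $W$ is assembled, in the pattern of $\Gamma(x)$, from contractible pieces with contractible overlaps. Indeed, the piece at a kept vertex is the double cover of a $4$-ball branched along a standard disc, and the other pieces are products of $U$ with intervals. So after removing the levels of the cuts, all components are simply connected.

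By Lemma \ref{hole} and the hypothesis, every cut lies in an open interval of levels on which $dt(\xi(ds_H))=0$ for active $\xi$ over $U$. Multiply $\chi_U$ by a function of the level that vanishes near the cuts and equals $1$ outside compact parts of these intervals. By \eqref{box}, Lemma \ref{cut}(1) applies with $u=s_H$. It gives the conclusion away from the cuts. Moving the cuts inside their intervals gives it everywhere.
\end{proof}

Consider a set of at most two walls. A private vertex $v$ is \emph{special} for this set if $H_v$ contains one of them. An edge of $\Gamma$ is \emph{ordinary} if its distance from every special vertex exceeds $P$. By Lemma \ref{surf}(2) there are at most $60$ special vertices, so at most $A$ edges are not ordinary.

An embedded cycle in $\Gamma(x)$ gives a closed path in $\Gamma$ without repeated edges. By the choice of the girth, it contains $3P$ consecutive edges that are ordinary for the walls near $x$. We call these an \emph{ordinary run}. The cycle can pass from following the directions of edges to opposing them, or conversely, only at kept vertices. Therefore
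\begin{equation}\label{turn}
\text{an ordinary run turns only at periodic vertices labelled by types of near walls.}
\end{equation}

\begin{lem}\label{one}
If at most one wall is near $x$, then $\xi(ds_H)=0$ for every active $\xi$ over $x$.
\end{lem}
\begin{proof}
By \eqref{turn}, the turning points of an ordinary run are at least $P$ apart. So the run contains a directed path of length $P$. This path meets a periodic vertex labelled by the type of $H$, which is a hole. Thus every cycle contains a hole, and Lemma \ref{forest} applies with $\mathcal E=\emptyset$.
\end{proof}

\subsection{Moving along a line}
It remains to treat points with two near walls. Let $z$ be a vertex of the tiling, and let $H$ be a wall through $z$. Let $Q(z,H)$ be the set of points around $z$ that lie in the zone of $H$ and are near the other two walls through $z$. An edge $e$ is \emph{blocked at $(z,H)$} if $\xi(ds_H,dt)=0$ for all active $\xi$ over $Q(z,H)$ in the middle of the slab of $e$.

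Starting from $e$, follow $\Gamma$ forwards according to the gluing over $z$, up to the first vertex $v^+$ with $z\in H_{v^+}$. Going backwards, define $v^-$ in the same way. The directed path from $v^-$ to $v^+$ has length less than $P$, because the periodic vertices of three different labels have $z\in H_v$.

\begin{lem}\label{block}
If $H$ lies in $H_{v^+}$ or in $H_{v^-}$, then $e$ is blocked at $(z,H)$.
\end{lem}
\begin{proof}
Say $H\subset H_{v^+}$; the other case is symmetric. Let $U$ be a box at a point of $Q(z,H)$. Number the levels in the slabs from $e$ up to $v^+$ by $t\in[0,l]$. The part over $U$ with $t\ge\frac14$ is a Riemannian product $U\times[\frac14,l]$. Choose a smooth function $b(t)$ that vanishes for $t\le\frac14$ and near $t=l$, with $b''>0$ on $(\frac14,l-\frac18]$. By (a) and \eqref{box}, for active $\xi$,
\[
L_\xi(\chi_U\,b(t)\,ds_H^2)=\chi_U\,b''(t)\,\xi(ds_H,dt)^2.
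\]
This vanishes for $t>l-\frac18$, by Lemma \ref{hole}. Apply $(*)$.
\end{proof}

\begin{lem}\label{line}
Let $\ell$ be a line, contained in the walls $H_1$ and $H_2$, and let $e$ be ordinary for these two walls. For a vertex $z\in\ell$ let $H(z)$ be the third wall through $z$. If $e$ is blocked at $(z,H(z))$ for one vertex $z\in\ell$, then the same holds for all of them.
\end{lem}
\begin{proof}
Let $Z\neq\emptyset$ be the set of vertices $z\in\ell$ such that $e$ is blocked at $(z,H(z))$. Let $z\notin Z$ be a vertex of $\ell$. By Lemma \ref{block}, each of $H_{v^\pm}$ contains $H_1$ or $H_2$. As $e$ is ordinary, $v^+$ and $v^-$ are periodic. They are joined by a directed path of length less than $P$, so their labels differ. By Lemma \ref{block} again, $e$ is blocked at both $(z,H_1)$ and $(z,H_2)$.

Write $s_i=s_{H_i}$. The line $\ell$ has a flat neighbourhood $\ell\times(-1,1)^2$, with coordinates $r,s_1,s_2$. Near a vertex $z$ we have $dr=\pm ds_{H(z)}$. Let $I_z\subset\ell$ be the interval $|s_{H(z)}|\le\frac12$ around $z$. Let $\chi(t)\ge0$ be smooth, and positive exactly in the middle of the slab of $e$. For a smooth function $f$ on $\ell$ supported off $\bigcup_{z\in Z}I_z$, put
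\[
h=f(r)\,\vartheta(s_1)\vartheta(s_2)\,\chi(t)\,dt^2.
\]

Compute $L_\xi(h)$ by (a), for active $\xi$. A term in which $\vartheta(s_i)$ is differentiated is supported over the zone of $H_i$ and contains the factor $\xi(ds_i,dt)$. By Lemma \ref{one}, this factor vanishes except over the sets $Q(z,H_i)$ with $z\in\ell$. Over such a set $f=0$ if $z\in Z$, and the factor vanishes if $z\notin Z$. So
\[
L_\xi(h)=f''(r)\,\vartheta(s_1)\vartheta(s_2)\chi(t)\,\xi(dr,dt)^2.
\]

Let $\lambda$ be the push-forward to $\ell$ of the measure $\vartheta(s_1)\vartheta(s_2)\chi(t)\,\xi(dr,dt)^2\,d\mu$. We have shown that $\int f''d\lambda=0$ for all such $f$. Thus $\lambda$ has an affine density on each open arc complementary to $\bigcup_{z\in Z}I_z$. This density vanishes near the ends of the arc, by the definition of $Z$. Hence $\lambda=0$ on all these arcs, and $e$ is blocked at $(z,H(z))$ for every $z\in\ell$.
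\end{proof}

\begin{prop}\label{zone}
For every wall $H$ and every active $\xi$ over its zone, $\xi(ds_H)=0$.
\end{prop}
\begin{proof}
By Lemma \ref{one} we need only consider $x\in Q(z,H)$. Let $\ell$ be the line through $z$ orthogonal to $H$, and let $\tau$ be its type. Let $\mathcal E$ be the set of edges blocked at $(z,H)$. It satisfies the first hypothesis of Lemma \ref{forest}, because Lemma \ref{one} covers the points of the box outside $Q(z,H)$.

Consider a cycle in $\Gamma(x)$. By \eqref{turn}, an ordinary run in it contains a directed path between two consecutive periodic vertices. So it contains a private vertex $v$ labelled $\tau$, and an ordinary edge $e$ at $v$. By Lemma \ref{surf}(3), $\ell$ crosses $H_v$ at some vertex $z'$. Lemma \ref{block} shows that $e$ is blocked at $(z',H(z'))$, and then Lemma \ref{line} shows that $e\in\mathcal E$. Thus every cycle is cut, and Lemma \ref{forest} applies.
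\end{proof}

\subsection{End of the proof}
Expand the product $\prod_H\bigl(\vartheta(s_H)+(1-\vartheta(s_H))\bigr)$, and split each term according to the components of its support. This gives a partition of unity $(\chi_K)$ on $M$, indexed by the cells $K$ of all dimensions of the tiling. The support of $\chi_K$ has a neighbourhood which is a ball. This ball meets only the walls containing $K$, each of them in a standard disc. Every factor $\vartheta(s_H)$ is locally constant outside the zone of $H$. So by Proposition \ref{zone}, $\chi_K$ is flat along $\xi(\theta)$, for every active $\xi$ and every covector $\theta$.

Multiply $\chi_K$ by a bump function of $t$ supported in the middle of a slab, and apply Lemma \ref{cut}(1) with $u=t$. We find that $\xi(dt)=0$ for every active $\xi$ in the middle of any slab.

Now let $v$ be a vertex of $\Gamma$. On the four slabs at $v$, let $\chi_v$ be a function of $|t|$ that equals $1$ for $|t|\le\frac12$ and $0$ for $|t|\ge\frac23$. Then $\chi_K\chi_v$ is flat along $\xi(\theta)$ for every active $\xi$ and every $\theta$. The surface $H_v$ contains at most one of the walls containing $K$. So the support of $\chi_K\chi_v$ lies either in two disjoint $4$-balls, or in the double cover of a $4$-ball branched along a standard disc. By Lemma \ref{cut}(2) there is no active bivector where $\chi_K\chi_v>0$.

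These sets cover $W$, so $\mu=0$. This contradiction proves part (1) of the Main Theorem. \qed

\section{Comparison with the K\"ahler examples}\label{new}

The following proposition completes the proof of the Main Theorem.

\begin{prop}
The signature of $W$ is zero, and $\pi_1(W)$ is not a K\"ahler group.
\end{prop}
\begin{proof}
The metric $g$ is locally a product of manifolds of dimension at most three. So its first Pontryagin form vanishes, and the signature is zero.

The projection $W\to M$ has a section, given by a level of a slab. Thus $\pi_1(M)$ is a retract of $\pi_1(W)$. By Carlson--Toledo \cite[Theorem 7.1]{CT}, a map from a compact K\"ahler manifold to a closed real hyperbolic manifold is homotopic to one that factors through a circle or a closed surface. If $\pi_1(W)$ were K\"ahler, the identity of $\pi_1(M)$ would factor through a group of cohomological dimension at most two. This is impossible, as $M$ is a closed aspherical $3$-manifold.
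\end{proof}

\begin{cor}\label{sw}
There is a closed $4$-manifold with negative curvature operator and signature zero that has $b^+>1$ and a non-zero Seiberg--Witten invariant, for each of its orientations.
\end{cor}
\begin{proof}
The Euler characteristic of $W$ is minus the sum of the Euler characteristics of the surfaces $H_v$, so it is at least $2m$. As the signature is zero, $b^+=b^-\ge m-1>1$. By Taubes \cite{Ta}, the canonical spin$^c$ structure of a closed symplectic $4$-manifold with $b^+>1$ has invariant $\pm1$. Apply this to the two forms of Proposition \ref{symp}.
\end{proof}

\section{Final remarks}\label{final}

\subsection{Further examples}
Every graph $\Gamma$ as in Step 1 gives an example, and so does every connected finite cover of $W$. The Euler characteristics of these manifolds are unbounded, so they have infinitely many homotopy types.

\subsection{The metric}
Section \ref{neg} shows that the metric can be taken of the form $g+\varepsilon h$, for all small $\varepsilon>0$. The tensor $h$ is not explicit. We make no claim about pinching, or about compatibility of the metric with the symplectic forms.

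\subsection{Higher dimensions}
Proposition \ref{symp} uses that the walls of $M$ are symplectic. For a hyperbolic $5$-manifold in place of $M$ the walls would be hyperbolic $4$-manifolds. So the direct extension of our construction to dimension six leads back to the question with which we began.

\end{document}
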